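\documentclass[10pt,english]{amsart}
\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Pan}{\mathbb{P}^{1,\mathrm{an}}_K}
\newcommand{\vv}{\vec{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
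\newcommand{\pa}{\partial}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rat}{Rat}
\DeclareMathOperator{\modu}{\mathcal{M}}

\begin{document}

\title[Rigidity of multipliers in any characteristic]
{Rigidity of multipliers in families of rational maps in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the non-isotrivial families of rational maps with constant multipliers over a field of any characteristic. As a consequence, the rigidity theorems of McMullen and Thurston hold for maps of degree $d$ in characteristic $p>d$, and any such map over a finite field is the reduction of a post-critically finite map in characteristic zero.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $\rat_d$ be the space of rational maps of degree $d\ge2$. By the work of Silverman~\cite{silverman}, its quotient $\modu_d$ under conjugacy is an affine scheme of finite type over $\bZ$, whose points in an algebraically closed field are the conjugacy classes of maps over that field. The elementary symmetric functions of the multipliers of $f^n$ at its $d^n+1$ fixed points define a morphism $\Lambda_n\colon\modu_d\to\bA_\bZ^{d^n+1}$.

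Two rigidity theorems hold in $\modu_d(\bC)$ outside the locus of flexible Latt\`es maps. According to McMullen~\cite{mcmullen}, the multipliers determine a conjugacy class up to finitely many choices. According to Thurston~\cite{DH}, post-critically finite maps admit no non-trivial deformation. The proofs rely on complex analysis, and in positive characteristic both statements have been known only in special cases.

\medskip

Favre~\cite{favre} showed that in a degenerating complex family either most multipliers blow up, or all of them stay bounded. In this paper we determine, in any characteristic, when they stay constant.

Let $k$ be an algebraically closed field of characteristic $p\ge0$, and let $L$ be an algebraic closure of $k(t)$. An \emph{algebraic family} is a rational map $f\in L(z)$, that is, a family parameterized by a curve over $k$. It is \emph{isotrivial} if it is conjugate over $L$ to an element of $k(z)$. A \emph{pluri-differential} of weight $\kappa\ge1$ is an expression $\eta=u(z)\,dz^\kappa$ with $u\ne0$, and $f^*\eta=(u\circ f)(f')^\kappa dz^\kappa$.

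A rational map over an algebraically closed field is \emph{tamely ramified} if all its ramification indices are non-zero in that field. This is automatic when $p=0$ or $p>d$. It is a \emph{flexible Latt\`es map} if it is induced on $E/\{\pm1\}\simeq\bP^1$ by $x\mapsto mx+\tau$, where $E$ is an elliptic curve, $\tau\in E[2]$, and $m\ge2$ is an integer with $p\nmid 2m$.

\begin{Theorem}\label{thm:main1}
Let $f$ be a non-isotrivial algebraic family of rational maps of degree $d\ge2$, in any characteristic. The following statements are equivalent.
\begin{enumerate}
\item All but finitely many cycles of $f$ have their multiplier in $k$.
\item There exist a rational pluri-differential $\eta$ over $L$ and $c\in k$ such that $f^*\eta=c\,\eta$.
\end{enumerate}
When $f$ is tamely ramified, they hold if and only if $f$ is a flexible Latt\`es map.
\end{Theorem}

Thus constant multipliers always come from an invariant differential. Besides the Latt\`es maps, Statement (2) covers inseparable maps ($c=0$), the maps $az+h(z)^p$ with $a\in k$ ($\eta=dz$), and the maps $z^rh(z)^p$ ($\eta=dz/z$). We deduce McMullen's theorem for all tamely ramified maps, with constants that do not depend on the field.

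\begin{Theorem}\label{thm:main2}
For any $d\ge2$ there exist integers $N(d)$ and $C(d)$ with the following property. For any algebraically closed field $k$, each fiber of $(\Lambda_1,\dots,\Lambda_{N(d)})$ in $\modu_d(k)$ contains at most $C(d)$ classes of tamely ramified maps that are not flexible Latt\`es maps.

In particular, when $p=0$ or $p>d$, this map is finite-to-one outside the flexible Latt\`es locus.
\end{Theorem}

The last assertion was conjectured by Levy~\cite{levy-mcmullen}. He obtained generic finiteness for $p>d$, and reduced the problem to families whose multipliers all lie in $\Fbar$. For a given $d$, spreading out the complex theorem only gives the result outside an unspecified finite set of primes. Our constants $N(d)$ and $C(d)$ are not explicit.

\medskip

The post-critical set of $f$ is the union of the forward orbits of its critical values, and $f$ is post-critically finite (PCF) when this set is finite. Benedetto, Ingram, Jones and Levy~\cite{BIJL} pointed out that for $p>d$ McMullen's theorem would imply Thurston's rigidity. We therefore obtain:

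\begin{Theorem}\label{thm:main3}
Suppose that $p=0$ or $p>d$. For any $n$, there are only finitely many classes in $\modu_d(k)$ whose post-critical set has at most $n$ points and which are not flexible Latt\`es maps. All of them are defined over the algebraic closure of the prime field.
\end{Theorem}

In characteristic $p>d$, a map is thus PCF exactly when it is a flexible Latt\`es map or is conjugate to a map defined over a finite field. The condition on $p$ is optimal: for every prime $p\le d$, Theorem~\ref{thm:main3} fails, and so does the last assertion of Theorem~\ref{thm:main2} as soon as $d\ge3$, see \S\ref{sec:examples}.

\medskip

Deuring~\cite{deuring} proved that any elliptic curve over $\Fbar$ lifts to a curve with complex multiplication. Theorem~\ref{thm:main3} yields the dynamical analogue. Fix a valuation ring $\cO_p$ of $\Qbar$ with residue field $\Fbar$, and let $S_f$ be the union of the critical and post-critical sets of $f$.

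\begin{Corollary}\label{cor:lift}
Suppose that $p>d$. Then any $f\in\rat_d(\Fbar)$ is the reduction of a PCF map $g\in\rat_d(\cO_p)$ for which reduction is a bijection $S_g\to S_f$ preserving local degrees.
\end{Corollary}

Let us outline the proof of Theorem~\ref{thm:main1}. As in~\cite{favre,JX}, we choose a place where the family degenerates, and we let $f$ act on the Berkovich projective line. All the work then takes place over this single non-Archimedean field (Theorem~\ref{thm:local}). There is no repelling rigid cycle to work with. Instead we construct a horseshoe of balls or of annuli, and inside it a repelling periodic point of type II. Near this point we prove a Liv\v{s}ic theorem: a contraction argument gives the only candidate for an invariant differential, and a computation over the residue field shows that the error term vanishes. Homoclinic orbits force this differential to be invariant under all return maps. We then extend one of its powers to the whole line by taking norms.

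\medskip

Theorems~\ref{thm:main1}--\ref{thm:main3} are known when $p=0$, although the proof given here uses no complex analysis. Ji and Xie~\cite{JX} had already removed Teichm\"uller theory from the proof of McMullen's theorem, by combining a degeneration with a study of complex homoclinic orbits, and we borrow these two ideas from them. The idea of solving a cohomological equation and continuing its solution goes back to Liv\v{s}ic~\cite{livsic} and Zdunik~\cite{zdunik}. The annuli below are those of the affine Bernoulli maps of Favre and Rivera-Letelier~\cite{FRL25}, see also Luo~\cite{luo}. Our construction of horseshoes of balls imitates Baker's use of the islands theorem~\cite{baker}, a non-Archimedean form of which is due to Benedetto~\cite{islands}.

In positive characteristic, $\Lambda_1$ is an embedding when $d=2$ by~\cite{silverman}, and Zhang~\cite{zhang} recently proved that $(\Lambda_1,\Lambda_2)$ is generically injective when $p\ne2$. Theorem~\ref{thm:main3} was known for quadratic maps~\cite{BIJL,pink}, for polynomials~\cite{ingram12}, and for some classes of maps with a periodic critical point~\cite{levy-thurston,FIP}. We refer to~\cite{ingram26} for polynomials of degree $d\ge p$ and for a recent account of the problem. Corollary~\ref{cor:lift} is due to Pink~\cite{pink} when $d=2$, and we follow his way of deducing liftability from finiteness.

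\section{Non-Archimedean dynamics and horseshoes}

\subsection{The Berkovich projective line}
In Sections 1--3, $K$ is an algebraically closed field which is complete for a non-trivial non-Archimedean absolute value, and $\tilde K$ is its residue field. We refer to~\cite{BR,benedetto} for the facts recalled here.

The Berkovich line $\Pan$ is a compact tree. In particular, the intersection of two connected subsets is connected. The complement $\bH$ of the set $\bP^1(K)$ of rigid points carries the distance $d_\bH$. We write $\zeta_s$ for the point associated with the disk $\{|z|\le s\}$, so that $\zeta_1$ is the Gauss point. A direction $\vv$ at $x$ corresponds to a component $B(\vv)$ of $\Pan\setminus\{x\}$. An \emph{open ball} is a set $B(\vv)$ with $x$ of type II or III, and a \emph{closed ball} is the complement of an open ball. Sets such as $\{r<|z|<R\}$ are understood as subsets of $\Pan$.

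Let $g$ be a non-constant rational map.
\begin{itemize}
\item[(P1)] The map $g$ is open and preserves types. If $U$ is open and connected, each component of $g^{-1}(U)$ is mapped onto $U$ by a finite flat morphism. As $U$ shrinks to $g(x)$, the components containing $x$ form a basis of neighborhoods of $x$.
\item[(P2)] The tangent map $Tg$ from directions at $x$ to directions at $g(x)$ is surjective, and $g(B(\vv))\supset B(Tg\cdot\vv)$.
\item[(P3)] Any segment is a finite union of segments on which $g$ is injective and multiplies $d_\bH$ by a positive integer.
\item[(P4)] If $y,y'$ are of type II and $g(x)=y$, then some segment $[x,x']$ is mapped homeomorphically onto $[y,y']$.
\item[(P5)] An analytic function without zeros has the form $c(1+h)$ on an open ball, and $cz^\mu(1+h)$ on an annulus $\{r<|z|<R\}$, where $c\in K^*$, $\mu\in\bZ$, and $|h|<1$ everywhere. In the second case, if $\mu\ne0$, it has degree $|\mu|$ and maps $\zeta_s$ to $\zeta_{|c|s^\mu}$.
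\end{itemize}
Note that (P4) follows from (P2) and (P3), since $g^{-1}([y,y'])$ lies in a finite tree. We also use the identity principle for meromorphic functions on connected open sets, and the fact that meromorphic functions on $\Pan$ are rational.

\begin{lem}\label{lem:balls}
Let $B$ be an open ball, and let $V$ be a component of $g^{-1}(B)$.
\begin{enumerate}
\item The complement of $V$ is a finite disjoint union of closed balls $D$, each satisfying $g(\pa D)=\pa B$ and $g(D)\supset\Pan\setminus B$.
\item If $V$ is a ball and $B'\subset B$ is an open ball, then all components of $V\cap g^{-1}(B')$ are balls.
\item There is a finite set $Z_g\subset\Pan$, depending only on $g$, such that $V$ is a ball whenever $B\cap Z_g=\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $V$ is a component of the complement of the finite set $g^{-1}(\pa B)$, which gives the balls $D$. The only direction at $\pa D$ not contained in $D$ is mapped to the direction $B$. Hence (1) follows from (P2).

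If a component in (2) were not a ball, one of its complementary balls would lie in $V$. By (1) we would get $g(V)\supset\Pan\setminus B'$, which is absurd.

For (3), let $\Gamma$ be the convex hull of $g^{-1}(\infty)$. Let $Z_g$ consist of $\infty$ and the endpoints of the finite tree $g(\Gamma)$. If $B$ avoids $Z_g$, then it avoids $g(\Gamma)$, so $\Gamma$ lies in one of the balls $D$. But each of these balls contains a pole by (1), so there is only one.
\end{proof}

\subsection{The Julia set}
From now on $f\in K(z)$ is separable of degree $d\ge2$, and does not have potential good reduction. Let $\cE$ be the set of rigid points with finite backward orbit. These points are periodic and totally ramified, so there are at most two of them by the Riemann--Hurwitz formula. If there were two, $f$ would be conjugate to $z^{\pm d}$. Thus either $\cE$ is empty, or $f$ is conjugate to a polynomial with $\cE=\{\infty\}$.

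By~\cite[Th\'eor\`emes A and E]{FRL10}, for any $y\in\Pan\setminus\cE$ the measures $d^{-n}f^{n*}\delta_y$ converge to a measure without atoms whose support is the Julia set $J$. We only retain the following consequence.
\begin{itemize}
\item[(P6)] The compact set $J$ is non-empty, totally invariant, disjoint from $\cE$, and has no isolated point. If an open set $U$ meets $J$ and $y\notin\cE$, then $y\in f^n(U)$ for all large $n$.
\end{itemize}

\subsection{Existence of horseshoes}
A \emph{subdomain} of an open ball $B$ is an open ball contained in $B$. A \emph{subdomain} of an annulus $B=\{r<|z|<R\}$, with $0<r<R<\infty$, is an annulus $\{r'<|z|<R'\}\subset B$.

\begin{prop}\label{prop:horseshoe}
In a suitable coordinate, there exist an open ball or an annulus $B$ meeting $J$, and two disjoint subdomains $V_1,V_2\Subset B$, such that $V_i$ is a component of $f^{-n_i}(B)$ for some $n_i\ge1$. When $B$ is an annulus, every component of an iterated preimage of a subdomain of $B$ is a subdomain of $B$.
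\end{prop}

\begin{proof}
Call a direction, or an open ball, \emph{essential} if it meets $J$. By (P2) and total invariance, any preimage of an essential direction under $Tf^n$ is essential.

\smallskip
\noindent\emph{Case 1: some point $y$ has three essential directions.}
Any essential ball $U$ contains an iterated preimage of $y$ by (P6). This preimage has three essential directions, and at most one contains $\pa U$. Hence $U$ contains two, and therefore arbitrarily many, disjoint relatively compact essential balls.

Fix two disjoint essential balls $B_1$ and $B_2$. We claim that any essential ball $U$ contains a ball which is a component of $f^{-n}(B_1\cup B_2)$ for some $n\ge1$. Take $g=f^n$ such that $g(U)$ meets both $B_1$ and $B_2$. One of these two balls does not contain the point $g(\pa U)$, so $U$ contains a component of its preimage. Each component $V\subset U$ of $g^{-1}(B_1\cup B_2)$ is an open ball $\hat V\subset U$ with finitely many closed balls removed. Choose $V$ with $\hat V$ minimal, and say $g(V)=B_1$. Suppose that a closed ball $D\subset\hat V$ has been removed. By Lemma~\ref{lem:balls}~(1), $g(D)\supset B_2$ and $g(\pa D)\notin B_2$. Thus $D$ contains a component $V'$ of $g^{-1}(B_2)$, and $\hat V'\subset D$ contradicts minimality. This proves the claim.

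Apply the claim to three disjoint relatively compact essential balls in $B_i$. We find two disjoint balls, relatively compact in $B_i$, which are components of iterated preimages of the same ball $B_{\sigma(i)}$. If $\sigma(i)=i$ for some $i$, we are done. Otherwise we take $B=B_1$, and pull back one of the two balls found in $B_2$ into each of the two balls found in $B_1$, using Lemma~\ref{lem:balls}~(2).

\smallskip
\noindent\emph{Case 2: no point has three essential directions.}
Then any three points of $J$ are aligned, and the convex hull of $J$ is a segment $[a,b]$ with $a\ne b$ in $J$. The points having two essential directions are exactly those of $I=(a,b)$, so that
\begin{equation}\label{eq:segment}
f^{-1}(I)\subset I~.
\end{equation}
By (P6), both $a$ and $b$ have iterated preimages in $J\setminus\{a,b\}\subset I$, hence are of type II or III. We may assume $a=\zeta_r$ and $b=\zeta_R$, and we set $B=\{r<|z|<R\}$.

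If $f(\zeta_s)\in I$, then $f$ has no zero or pole $x$ with $|x|=s$. Indeed, $f([\zeta_s,x])$ would contain a subsegment of $I$, whereas $[\zeta_s,x]$ meets $I$ in only one point, contradicting~\eqref{eq:segment}.

Any component $V$ of $f^{-1}(B)$ contains such a point $\zeta_s$, by (P1) and~\eqref{eq:segment}. Let $A=\{s_1<|z|<s_2\}$, with $0\le s_1<s<s_2\le\infty$, be the largest annulus free of zeros and poles of $f$. Write $f=cz^\mu(1+h)$ on $A$. We have $\mu\ne0$, since otherwise $f(A)$ would not meet $[0,\infty]$. By the previous paragraph the boundary points of $A$ are not mapped into $I$. Hence $A$ contains $\{r<|cz^\mu|<R\}$, and this annulus is $V$. It is contained in $B$ by~\eqref{eq:segment}. The last assertion of the proposition follows by induction.

Suppose that $f^{-1}(B)$ is a single annulus. It contains all but finitely many points of $J$, so its closure contains $a$ and $b$, and it equals $B$. This gives $d=|\mu|=1$, which is absurd. Therefore $f^{-2}(B)$ consists of at least four disjoint annuli, and at least two of them are relatively compact in $B$.
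\end{proof}

\section{Non-Archimedean maps with constant multipliers}

This section and the next one are devoted to the following local form of Theorem~\ref{thm:main1}. No tameness assumption is made.

\begin{thm}\label{thm:local}
Let $k\subset K$ be an algebraically closed subfield on which the absolute value is trivial. Let $f\in K(z)$ be separable of degree $d\ge2$, without potential good reduction. Suppose that all but finitely many rigid cycles of $f$ have their multiplier in $k$.

Then there exist a rational pluri-differential $\eta_f$ and $c\in k^*$ such that $f^*\eta_f=c\,\eta_f$.
\end{thm}

The fields $k$, $K$ and $\tilde K$ have the same characteristic $p$, and we set $q=\max\{p,1\}$. Two elements of $k$ at distance $<1$ are equal. Let $\Sigma$ be the set of rigid periodic points whose multiplier is not in $k^*$. It is finite, since $f$ has finitely many critical points. Critical points are always understood to be rigid.

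\subsection{A homoclinic model}
We treat two cases at the same time. For $\rho>1$, set
\[
\begin{array}{lll}
X_\rho=\{|z|<\rho\}, &\omega=dz &\text{in the ball case,}\\
X_\rho=\{\rho^{-1}<|z|<\rho\}, &\omega=dz/z &\text{in the annulus case.}
\end{array}
\]
Given $X=X_R$, a \emph{branch} is a map $G=f^n|_V\colon V\to X$ with $n\ge1$, where $V\Subset X$ is a subdomain which is a component of $f^{-n}(X)$ and contains no critical point of $f^n$. The composition of two branches, restricted to any component of its domain of definition, is a branch. This follows from Lemma~\ref{lem:balls}~(2) and (P5).

\begin{prop}\label{prop:model}
In one of the two cases, there exist a coordinate $z$, a real number $R>1$ and an integer $m\ge2$ such that $X=X_R$ has the following properties.
\begin{enumerate}
\item The set $X$ meets $J$ and is disjoint from $\Sigma$.
\item There is a branch $F\colon X_{R^{1/m}}\to X$ of the form $F=P\cdot(1+h)$, where $|h|<1$ and $P$ is a monic polynomial of degree $m$ with coefficients of norm $\le1$. In the annulus case, $P=z^m$.
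\item There are branches $G_j\colon Y_j\to X$ with pairwise disjoint domains, such that any neighborhood of $\zeta_1$ contains $Y_j$ for all large $j$.
\item For any $n$ and all large $j$, every component of $f^{-n}(Y_j)$ contained in $X$ is a subdomain of $X$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $B,V_1,V_2$ as in Proposition~\ref{prop:horseshoe}, and let $\Phi\colon V_1\sqcup V_2\to B$ be equal to $f^{n_i}$ on $V_i$. The \emph{itinerary} of a point $x$ is the finite or infinite word $i_0i_1\cdots$ given by $\Phi^j(x)\in V_{i_j}$, for as long as this makes sense. The points whose itinerary starts with a given non-empty word $\gamma$ form a non-empty finite union of relatively compact subdomains, each of which is mapped onto $B$ by $\Phi^{|\gamma|}$.

Let $Z$ be the union of $\Sigma$ and the set of critical points of $\Phi$. For $s\ge1$, consider the words $\alpha=1^{2s}22$ and $\beta=1^{2s+1}22$. Let $\cK_s\subset\{1,2\}^\bN$ be the set of all shifts of infinite concatenations of $\alpha$ and $\beta$. These sets are compact and pairwise disjoint. As $Z$ is finite, we can fix $s$ such that $\cK_s$ contains the itinerary of no point of $Z$. By compactness, there is an integer $M$ such that no point of $Z$ has an itinerary starting with the first $M$ letters of an element of $\cK_s$. Consequently:
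\begin{itemize}
\item[$(*)$] if the itinerary of $x$ starts with $\gamma\alpha^M$, where $\gamma$ is a possibly empty concatenation of $\alpha$ and $\beta$, then $x\notin\Sigma$ and $x$ is not critical for $\Phi^{|\gamma|}$.
\end{itemize}
Let $F\colon W_1\to B$ and $G\colon W'\to B$ be the restrictions of $\Phi^{|\alpha|}$ and $\Phi^{|\beta|}$ to one of the subdomains attached to $\alpha$ and to $\beta$ respectively. Set $W_0=B$.

\smallskip
Suppose first that $B$ is an annulus. Then $F=cz^m(1+h)$. Here $m>0$ because each letter occurs an even number of times in $\alpha$, and $m\ge2$ because $W_1\Subset B$. Rescale $z$ so that $c=1$. Then $B=\{r_0<|z|<R_0\}$ with $r_0<1<R_0$, and
\[W_j:=F^{-j}(B)=\{r_0^{1/m^j}<|z|<R_0^{1/m^j}\}~.\]
We choose $R>1$ such that $X_R\subset W_M$.

Suppose now that $B$ is a ball, which we may assume to be bounded. Since $W_1\Subset B$, Rouch\'e's theorem gives a rigid fixed point of $F$, and we put it at $0$. Let $W_{j+1}=\{|z|<R_{j+1}\}$ be the component of $F^{-1}(W_j)$ containing $0$. The radii $R_j$ are strictly decreasing. The number of zeros of $F$ in $W_{j+1}$ is non-increasing, hence equal to some $m\ge1$ for all $j\ge j_0$, where we take $j_0\ge M$. On $W_{j_0+1}$ we have $F=cP\cdot(1+h)$, with $P$ monic of degree $m$ having its roots in $\bigcap W_j$. Thus $R_j=|c|R_{j+1}^m$ for $j\ge j_0$. If $m=1$, then $|F'(0)|=|c|>1$ and $0\in\Sigma$, contradicting $(*)$. Hence $m\ge2$, and we rescale so that $c=1$. Then $R_j$ decreases to $1$, and the roots of $P$ have norm $\le1$. We set $X=W_{j_0}$.

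\smallskip
In both cases, itineraries of points in $X$ start with $\alpha^M$, and $W_j\Subset X$ for large $j$. Since $F^j(W_j)=B$ meets $J$, Properties (1) and (2) follow from $(*)$.

For large $j$, let $Y_j$ be a component of
\[\{x\in W_j,\ F^j(x)\in W' \text{ and } G(F^j(x))\in X\}~,\]
and set $G_j=G\circ F^j$ on $Y_j$. Itineraries of points in $Y_j$ start with $\alpha^j\beta\alpha^M$. So $G_j$ is a branch by $(*)$, and $Y_j\subset W_j\setminus W_{j+1}$. Any neighborhood of $\zeta_1$ contains $\{\rho^{-1}<|z|<\rho,\ |z|\ne1\}$ for some $\rho>1$, and this proves (3).

In the annulus case, (4) is part of Proposition~\ref{prop:horseshoe}. In the ball case, it follows from Lemma~\ref{lem:balls}~(3) because the $Y_j$ are disjoint.
\end{proof}

\begin{rem}\label{rem:char}
The ball case only occurs when $p>0$. Indeed, $F'$ has no zero in the closed unit disk, so its reduction $\tilde P'$ is constant, while $\deg\tilde P\ge2$.
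\end{rem}

\subsection{Fixed points of branches}
We fix $X$, $F$ and the $G_j$ as above. The next lemma expresses the assumption on multipliers as a divisibility. The exponent $q$ takes care of multiple fixed points.

\begin{lem}\label{lem:branch}
Let $G\colon V\to X$ be a branch of degree $D$.
\begin{enumerate}
\item The function $G(z)-z$ has at least $\max\{1,D-1\}$ zeros in $V$, counted with multiplicity.
\item There is a unique $a_G\in k^*$ such that $|G^*\omega/\omega-a_G|<1$ on $V$. It is the multiplier of every rigid fixed point of $G$, and it is multiplicative under composition.
\item Let $\eta=u\,\omega^q$ with $u$ analytic without zeros on $X$. Then $G^*\eta/\eta-a_G^q$ is divisible by $G(z)-z$ in the ring of analytic functions on $V$.
\end{enumerate}
\end{lem}

\begin{proof}
In the ball case, $G(z)-z$ has $D$ zeros by Rouch\'e's theorem. If $x$ is one of them, then $G'(x)\in k^*$ because $x\notin\Sigma$. As $G'$ has no zero, (P5) gives $|G'-G'(x)|<1$.

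In the annulus case, write $G=cz^\mu(1+h)$, where $|\mu|=D\ge2$. The function $|G/z|$ is $>1$ near one end of $V$ and $<1$ near the other one. The Newton polygon then shows that $G/z-1$ has $|\mu-1|$ zeros. Moreover $G^*\omega/\omega=\mu+zh'/(1+h)$, and the last term has norm $<1$. At a fixed point $G^*\omega/\omega$ equals the multiplier, which lies in $k^*$. Hence $\mu\ne0$ in $k$, and we take $a_G=\mu$.

In both cases, the multiplier of any fixed point lies in $k$ at distance $<1$ from $a_G$, so it equals $a_G$. Uniqueness and multiplicativity are clear. This proves (1) and (2).

Let $x$ be a zero of $G(z)-z$ of order $e$, and write $\eta=w\,dz^q$. Then
\[G^*\eta/\eta=(G')^q\,(w\circ G)/w\equiv(G')^q \pmod{(z-x)^e}~.\]
This proves (3) at $x$ when $e=1$. If $e\ge2$, then $a_G=1$ and $G'\equiv1$ modulo $(z-x)^{e-1}$. This forces $p>0$, since for $p=0$ we are in the annulus case by Remark~\ref{rem:char}, and $a_G=\mu\ne1$. So $(G')^q-1=(G'-1)^p$ vanishes at $x$ to order at least $p(e-1)\ge e$.
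\end{proof}

\subsection{A Liv\v{s}ic theorem}
Write $a=a_F$.

\begin{prop}\label{prop:livsic}
There is an analytic function $u$ on $X$ with $|u-1|<1$ such that $\eta=u\,\omega^q$ satisfies $F^*\eta=a^q\eta$.
\end{prop}

\begin{proof}
Set $\phi=(F^*\omega/(a\omega))^q$, so that $|\phi-1|<1$ on $X_{R^{1/m}}$. We have to solve $\phi\cdot(u\circ F)=u$.

\smallskip
\noindent\emph{Step 1: an adapted basis.}
For $\rho\ge1$, let $\cO(\rho)$ be the Banach algebra of analytic functions on $\{|z|\le\rho\}$ in the ball case, and on $\{\rho^{-1}\le|z|\le\rho\}$ in the annulus case, with the sup norm $\|\cdot\|_\rho$. In the annulus case, set $e_l=z^l$ for $l\in\bZ$. In the ball case, write $l\in\bN$ in base $m$ as $l=\sum l_jm^j$, and set
\[e_l=\prod_{j\ge0}(P^{\circ j})^{l_j}~,\]
where $P^{\circ j}$ is the $j$-th iterate of $P$. This is a monic polynomial of degree $l$ with coefficients of norm $\le1$, so the change of basis from $(z^l)$ to $(e_l)$ is unitriangular with integral entries. In both cases any element of $\cO(\rho)$ has a unique expansion $\sum c_le_l$, compatible with restriction to smaller $\rho$, and
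\[\Big\|\sum c_le_l\Big\|_\rho=\max|c_l|\rho^{|l|}~,\qquad e_0=1~,\qquad e_l\circ P=e_{ml}~.\]
Define $T(\sum c_le_l)=\sum_{l\ne0}c_{ml}\,e_l$. Then $\|Tw\|_{\rho^m}\le\|w\|_\rho$ for all $w\in\cO(\rho)$.

\smallskip
\noindent\emph{Step 2: the candidate.}
Fix $1<\rho<R^{1/m}$, and let $\theta=\max\{\|h\|_\rho,\|\phi-1\|_\rho\}<1$. For $v\in\cO(\rho^m)$, set $Sv=\phi\cdot(v\circ F)-v\circ P$. Since $S(z^l)=P(z)^l(\phi(1+h)^l-1)$, we have $\|Sv\|_\rho\le\theta\|v\|_{\rho^m}$.

Let $\cO^0\subset\cO(\rho^m)$ be the closed subspace where the coefficient of $e_0$ vanishes. For $v\in\cO^0$ we have $T(v\circ P)=v$ and $\|v\|_\rho\le\rho^{1-m}\|v\|_{\rho^m}$. The affine map
\[v\longmapsto T(v-Sv-(\phi-1))\]
is therefore a contraction of $\cO^0$, with ratio at most $\max\{\theta,\rho^{1-m}\}$. Its fixed point satisfies $\|v\|_{\rho^m}\le\theta$. By uniqueness, the fixed points obtained for different values of $\rho$ agree. They define an analytic function $v$ on $X$ with $|v|<1$. Set $u=1+v$ and
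\[\Delta:=\phi\cdot(u\circ F)-u=(\phi-1)+Sv+v\circ P-v~.\]
By construction $T\Delta=0$. In other words, the expansion of $\Delta$ only involves $e_0$ and the $e_l$ with $m\nmid l$.

\smallskip
\noindent\emph{Step 3: the error term vanishes.}
Suppose that $\Delta\ne0$, and pick $\eps\in K^*$ with $|\eps|=\|\Delta\|_1<1$. Reductions of elements of $\cO(1)$ of norm $\le1$ lie in $A=\tilde K[z]$ in the ball case, and in $A=\tilde K[z^{\pm1}]$ in the annulus case. The reduction of $\Delta/\eps$ is a non-zero element
\[\delta=c_0+\sum_{l\in I}c_l\tilde e_l~,\]
where $I$ is a finite set of integers not divisible by $m$.

We have $F^*\eta=a^q(1+\Delta/u)\,\eta$. By Lemma~\ref{lem:branch}~(3) applied to the branch $F^n$, the function
\[\frac1\eps\Big(\prod_{i=0}^{n-1}\big(1+(\Delta/u)\circ F^i\big)-1\Big)\]
is divisible by $F^n(z)-z$ in $\cO(1)$. It has norm $\le1$, and its reduction is $\sum_{i<n}\delta\circ\tilde P^{\circ i}$. As $\|\cdot\|_1$ is multiplicative and $\|F^n(z)-z\|_1=1$, we get
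\begin{equation}\label{eq:birkhoff}
nc_0+\sum_{l\in I}\sum_{i=0}^{n-1}c_l\,\tilde e_l\circ\tilde P^{\circ i}=0
\quad\text{in } A_n:=A/(\tilde P^{\circ n}(z)-z)~.
\end{equation}

Take $n$ non-zero in $\tilde K$, and so large that $2|l|m^{n/2}<m^n-1$ for all $l\in I$. The classes of $\tilde e_0,\dots,\tilde e_{m^n-2}$ are linearly independent in $A_n$. For $l\in I$, let $r(l,i)\in\{1,\dots,m^n-2\}$ be the remainder of $lm^i$ modulo $m^n-1$. Then
\[\tilde e_l\circ\tilde P^{\circ i}=\tilde e_{r(l,i)}\quad\text{in }A_n~.\]
This is clear in the annulus case. In the ball case, it holds because $\tilde P^{\circ(j+n)}=\tilde P^{\circ j}$ in $A_n$, and multiplication by $m$ modulo $m^n-1$ permutes the $n$ digits of $l$ cyclically.

The integers $r(l,i)$, for $l\in I$ and $0\le i<n$, are pairwise distinct. Indeed, suppose that $r(l,i)=r(l',i')$. After exchanging the two pairs if necessary, we can find $0\le j\le n/2$ with $j\equiv i'-i$ modulo $n$. Then $l\equiv l'm^j$ modulo $m^n-1$, hence $l=l'm^j$ by our choice of $n$. Since $m\nmid l$, we get $j=0$ and $(l,i)=(l',i')$.

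Equation~\eqref{eq:birkhoff} now gives $c_0=0$ and $c_l=0$ for all $l\in I$. This contradicts $\delta\ne0$.
\end{proof}

\section{Extension of the invariant differential}

\subsection{Invariance under return maps}
Let $\eta$ be the pluri-differential on $X$ given by Proposition~\ref{prop:livsic}. Write $X^j=X_{R^{1/m^j}}$, so that $F^j\colon X^j\to X$ is a branch of degree $m^j$.

\begin{lem}\label{lem:allbranches}
For any branch $G\colon V\to X$, we have $G^*\eta=a_G^q\,\eta$.
\end{lem}

\begin{proof}
Set $\Psi=G^*\eta/\eta-a_G^q$. For $j\ge1$, let $H$ be the restriction of $F^j\circ G$ to a component of $G^{-1}(X^j)$. It is a branch of degree at least $m^j$, and $H^*\eta/\eta-a_H^q=a^{jq}\Psi$ on its domain. By Lemma~\ref{lem:branch}, $\Psi$ has at least $m^j-1$ zeros, counted with multiplicity, in $G^{-1}(X^1)$. This set is relatively compact in $V$ and $j$ is arbitrary, so $\Psi=0$.
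\end{proof}

\begin{lem}\label{lem:gauss}
Let $g$ be an iterate of $f$, and let $w\in X$ satisfy $g(w)=\zeta_1$. Then $g^*\eta/\eta$ is constant near $w$.
\end{lem}

\begin{proof}
Choose a connected open neighborhood $U\subset X$ of $\zeta_1$ such that the component $U'$ of $g^{-1}(U)$ containing $w$ is relatively compact in $X$. By Proposition~\ref{prop:model}, for $j$ large $Y_j$ lies in $U$ and contains no critical value of $g$, and any component $V\subset U'$ of $g^{-1}(Y_j)$ is a subdomain. Then $G_j$ and $G_j\circ g|_V$ are both branches. By Lemma~\ref{lem:allbranches}, $g^*\eta/\eta$ is constant on $V$, hence on $U'$.
\end{proof}

Let us say that a connected open set $U\supset X$ is \emph{good} if some power $\eta^\kappa$, $\kappa\ge1$, extends to a meromorphic pluri-differential $\eta_U$ on $U$. The intersection of two good sets is connected, so their union is good.

\begin{lem}\label{lem:continuation}
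Let $U$ be good and $n\ge1$. Then $f^{n*}\eta_U/\eta^\kappa$ is locally constant on $X\cap f^{-n}(U)$.
\end{lem}

\begin{proof}
It suffices to prove that this function is constant near any type II point $x\in X\cap f^{-n}(U)$. Set $y=f^n(x)$ and $\ell=(1-\frac1m)\log R$, and pick $j$ with $j\ell>d_\bH(y,\zeta_1)$. Here we also write $F$ for the iterate of $f$ that defines this branch. Choose $x'\in X^j$ with $F^j(x')=x$, and set $g=f^n\circ F^j$. By (P4), there is a segment $[x',w]$ which $g$ maps homeomorphically onto $[y,\zeta_1]\subset U$.

We claim that $[x',w]\subset X$. Otherwise this segment passes through $\zeta_R$, or through $\zeta_{1/R}$ in the annulus case. The two situations are symmetric, and we consider the first one. Then $[x',w]$ contains the $j$ non-overlapping segments
\[I_i=[\zeta_{R^{1/m^{i+1}}},\zeta_{R^{1/m^i}}]~,\qquad 0\le i<j~.\]
The map $F^i$ sends $I_i$ homeomorphically onto $I_0$, which has length $\ell$. Thus $f^n\circ F^{j-i}$ is injective on $I_0$, and its image $g(I_i)$ has length at least $\ell$ by (P3). We obtain $d_\bH(y,\zeta_1)\ge j\ell$, a contradiction.

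The points $x'$ and $w$ therefore lie in the same component of $X\cap g^{-1}(U)$. By Lemma~\ref{lem:gauss}, $g^*\eta_U/\eta^\kappa$ is constant on this component. Near $x'$ we have
\[g^*\eta_U/\eta^\kappa=a^{jq\kappa}\,\big(f^{n*}\eta_U/\eta^\kappa\big)\circ F^j~,\]
and the lemma follows since $F^j$ is open.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
Let $\Omega$ be the union of all good sets. Any compact subset of $\Omega$ lies in a good set. We first show that $\Omega\supset\Pan\setminus\cE$. Since the latter set is connected, it suffices to prove that any point $y\notin\cE$ in the closure of $\Omega$ belongs to $\Omega$.

By (P6) and (P1), there exist an iterate $g$ of $f$, a connected open neighborhood $U'$ of $y$, and a component $V\subset X$ of $g^{-1}(U')$. Let $D$ be the degree of the finite flat map $g\colon V\to U'$, and let $\Nm$ be the associated norm on meromorphic functions. As $g$ is separable, we can write $\eta=\varphi\cdot g^*(dz^q)$ on $V$, with $\varphi$ meromorphic.

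Choose a good set $U$ meeting $U'$, and write $\eta_U=\xi\,dz^{q\kappa}$. By Lemma~\ref{lem:continuation}, the function $(\xi\circ g)/\varphi^\kappa$ is locally constant on $V\cap g^{-1}(U)$. Taking norms, we see that $\xi^D/\Nm(\varphi)^\kappa$ is locally constant on $U\cap U'$. This set is connected, so $\xi^D$ coincides there with a constant multiple of $\Nm(\varphi)^\kappa$, which is meromorphic on $U'$. Hence $\eta_U^D$ extends to $U\cup U'$, and $y\in\Omega$.

\smallskip
Suppose that $\cE=\emptyset$. Then $\Pan$ is good, and a power of $\eta$ extends to a rational pluri-differential $\eta_f$. By Lemma~\ref{lem:continuation}, $f^*\eta_f/\eta_f$ is constant on $X$, hence everywhere.

\smallskip
Otherwise, we change the coordinate so that $f$ is a monic polynomial and $\cE=\{\infty\}$. For $x\in K$, let $o(x)\in\bQ$ be the order of $\eta_U$ at $x$ divided by its weight. This does not depend on the good set $U\ni x$, and the support of $o$ is finite in any bounded set. Let $B$ be a bounded ball meeting $X$, and let $U$ be a good set containing $B\cup f(B)$. Then $f^*\eta_U/\eta_U$ is constant on $B$ by Lemma~\ref{lem:continuation}. As $B$ can be arbitrarily large,
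\begin{equation}\label{eq:order}
o(x)=\deg_x(f)\,o(f(x))+\ord_x(f')\quad\text{for all }x\in K~.
\end{equation}
For $\rho$ large, $f$ is an unramified cover of degree $d$ from $C_i=\{\rho^{d^i}<|z|\le\rho^{d^{i+1}}\}$ onto $C_{i+1}$, for all $i\ge0$. By~\eqref{eq:order}, the number $N_i$ of points of $C_i$ in the support of $o$ satisfies $N_i=dN_{i+1}$. So all the $N_i$ vanish, and $o$ has finite support. Choose $\kappa\ge1$ such that $\kappa\,o$ takes integer values, and set
\[\eta_f=\prod_{x\in K}(z-x)^{\kappa\,o(x)}\,dz^\kappa~.\]
By~\eqref{eq:order}, $f^*\eta_f/\eta_f$ has no zero or pole in $K$, so it is constant.

\smallskip
In both cases $f^*\eta_f=c\,\eta_f$ with $c\in K^*$, and $\eta_f$ has no zero or pole in $X$. Evaluating at a rigid fixed point of $F$, we see that a power of $c$ is a power of $a$. Hence $c\in k^*$, and Theorem~\ref{thm:local} is proved.\qed

\section{Rigidity of algebraic families}

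\subsection{Proof of Theorem~\ref{thm:main1}}
Suppose that $f^*\eta=c\,\eta$, with $\eta$ of weight $\kappa$ and $c\in k$. At a point of period $n$ outside the divisor of $\eta$, the multiplier satisfies $\la^\kappa=c^n$. So (2) implies (1).

Assume (1). If $f$ is inseparable, take $\eta=dz$ and $c=0$. Suppose that $f$ is separable. Since $\modu_d$ is affine and $f$ is not isotrivial, some regular function on $\modu_d$ takes at $[f]$ a value in $L\setminus k$. Choose an absolute value on $L$, trivial on $k$, for which this value has norm $>1$. Over the completion $K$ of $L$, the map $f$ does not have potential good reduction. Theorem~\ref{thm:local} gives $c\in k^*$, $\kappa\ge1$ and $u\in K(z)^*$ such that $(u\circ f)(f')^\kappa=cu$. For $u$ of bounded degree, this is a system of polynomial equations and inequations over $L$ in the coefficients of $u$. It has a solution in $L$ by the Nullstellensatz, which proves (2).

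\smallskip
A flexible Latt\`es map satisfies (2), with $\eta$ the quadratic differential induced by the square of an invariant form on $E$. Conversely, suppose that $f$ is tamely ramified and satisfies (2). Then $c\ne0$, and we adapt the classical orbifold argument, see~\cite{DH,milnor}. For $x\in\bP^1(L)$, set $\nu(x)=1+\ord_x(\eta)/\kappa$. Tameness and the degree formula give
\[\nu(x)=\deg_x(f)\,\nu(f(x))~,\qquad\sum_x(1-\nu(x))=2~.\]
A point with infinite backward orbit has an iterated preimage where $\nu=1$, so it satisfies $1/\nu(x)\in\bN^*$. A point with finite backward orbit is periodic and totally ramified, so it satisfies $\nu(x)=0$. It follows that $Q=\{\nu\ne1\}=\{0\le\nu\le\frac12\}$ is forward invariant, contains all critical values, and has $2$, $3$ or $4$ elements.

If $\#Q=2$, then $\nu=0$ on $Q$ and $f^{-1}(Q)=Q$. Thus $f$ is conjugate to $z^{\pm d}$, and is isotrivial.

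If $\#Q=3$, we may assume $Q=\{0,1,\infty\}$. Any tame cover of $\bP^1_L$ branched only over $Q$ is defined over $k$, see~\cite[Expos\'e XIII]{SGA1}. Hence $f=f_0\circ\psi$ with $f_0\in k(z)$ and $\psi\in\PGL(2,L)$. As $\psi(Q)\subset f_0^{-1}(Q)\subset\bP^1(k)$, we get $\psi\in\PGL(2,k)$, and $f$ is again isotrivial.

Therefore $\#Q=4$ and $\nu=\frac12$ on $Q$. All critical points have local degree $2$, so $p\ne2$. Write $Q=\{0,1,\infty,\la\}$ and $\Pi(z)=z(z-1)(z-\la)$. The quadratic differential $dz^2/\Pi$ has the same divisor as its pull-back by $f$. So $(f')^2\,\Pi=b^2\,\Pi\circ f$ for some $b\in L^*$, and
\[(z,y)\longmapsto(f(z),\,yf'(z)/b)\]
is a self-map of the elliptic curve $E_\la\colon y^2=\Pi(z)$. It commutes with $-1$, hence it has the form $x\mapsto\chi(x)+\tau$ with $\chi\in\End(E_\la)$ and $\tau\in E_\la[2]$. If $\la\in k$, then $\chi$ and $\tau$ are defined over $k$ and $f$ is isotrivial. So $j(E_\la)$ is transcendental over the prime field, which implies $\End(E_\la)=\bZ$, see~\cite{deuring}. Thus $\chi$ is the multiplication by an integer, and $p$ does not divide it because $f$ is separable. This shows that $f$ is a flexible Latt\`es map.\qed

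\subsection{Proof of Theorems~\ref{thm:main2} and~\ref{thm:main3}}
When $d=m^2$, let $\ell_{\la,\tau}$ be the map induced on the $z$-line by $x\mapsto mx+\tau$ on $E_\la$. The four choices of $\tau\in E_\la[2]$ give four morphisms from $\bA^1\setminus\{0,1\}$ to $\rat_d$ over $\bZ[1/2d]$, and the flexible Latt\`es maps are the conjugates of the $\ell_{\la,\tau}$. By Chevalley's theorem, their classes form a constructible subset of $\modu_d$. The same holds for tamely ramified maps, and for maps whose post-critical set has at most $n$ points, since these are first-order conditions on the coefficients.

We use the following observation. If $Z\subset\modu_d\otimes k$ is constructible and $Z(k)$ is infinite, then $Z$ contains the generic point of a curve. Hence $Z(L)$ contains the class of a non-isotrivial algebraic family.

\smallskip
Let us prove Theorem~\ref{thm:main2}. The equations $\Lambda_n(x)=\Lambda_n(x')$ for $n\le N$ define a decreasing sequence of closed subschemes of the Noetherian scheme $\modu_d\times_\bZ\modu_d$. It is stationary from some index $N(d)$ on. Let $\cT\subset\modu_d$ be the constructible set of tamely ramified classes that are not flexible Latt\`es.

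Suppose that a fiber of $\Lambda=(\Lambda_1,\dots,\Lambda_{N(d)})$ meets $\cT(k)$ in an infinite set, and let $x$ be a point of this set. We get a non-isotrivial family $f$ with $[f]\in\cT(L)$ and $\Lambda(f)=\Lambda(x)$. Then $\Lambda_n(f)=\Lambda_n(x)$ for all $n$, so all multipliers of $f$ lie in $k$. This contradicts Theorem~\ref{thm:main1}.

Write $\cT$ as a finite union of locally closed subschemes. We have shown that $\Lambda$ is quasi-finite on each of them. The geometric fibers of a quasi-finite morphism between schemes of finite type over $\bZ$ have bounded cardinality, and this gives $C(d)$.

\smallskip
For Theorem~\ref{thm:main3}, we use~\cite[Theorem~1.5]{BIJL}: over a complete algebraically closed non-Archimedean field of residue characteristic $0$ or $>d$, any cycle of a degree $d$ map whose multiplier satisfies $0<|\la|<1$ attracts a critical point with infinite orbit.

Let $f$ be a PCF algebraic family of degree $d$. If it had a multiplier $\la\in L\setminus k$, we could find an absolute value on $L$, trivial on $k$, with $0<|\la|<1$. This is excluded by the result just quoted. Since $f$ is tamely ramified, Theorem~\ref{thm:main1} shows that it is isotrivial or a flexible Latt\`es map.

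By the observation above, the constructible set considered in Theorem~\ref{thm:main3} is finite. It is defined over the prime field, so its points are algebraic over that field.\qed

\subsection{Proof of Corollary~\ref{cor:lift}}
We may replace $f$ by a conjugate, since M\"obius transformations lift to $\cO_p$. The set $S=S_f$ is finite because $f$ is defined over a finite field. If $\#S=2$, then $f$ is conjugate to $z^{\pm d}$ and the result is clear. If $f=\ell_{\la,\tau}$, we lift $\la$ arbitrarily. In this case $S$ is the image of $E_\la[2m]$, and reduction is bijective on $2m$-torsion points. We thus assume that $n=\#S\ge3$, that $S\supset\{0,1,\infty\}$, and that $f$ is not a flexible Latt\`es map.

Let $\cY$ be the scheme of pairs $(g,(z_s)_{s\in S})$, where $g\in\rat_d$ and the $z_s$ are distinct points of $\bP^1$ with $z_s=s$ for $s\in\{0,1,\infty\}$. It is smooth over $\bZ$ of relative dimension $2d-2+n$. Write $e_s=\deg_s(f)$. Let $\cX\subset\cY$ be the closed subscheme where, for each $s$, the map $g$ takes the value $z_{f(s)}$ at $z_s$ with multiplicity at least $e_s$. It is locally defined by
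\[\sum_{s\in S}e_s=2d-2+n\]
equations. By Krull's theorem, its local ring $A$ at the closed point given by $(f,S)$ has dimension at least $1$.

At any geometric point of $\cX$ of characteristic $0$ or $p$, the Riemann--Hurwitz formula shows that $\deg_{z_s}(g)=e_s$ for all $s$, and that $g$ has no other critical point. Thus $g$ is PCF and $S_g=\{z_s\}$.

Let $\cX'\subset\cX(\Fbar)$ be the set where $g$ is a flexible Latt\`es map. Its complement is finite by Theorem~\ref{thm:main3}, since each conjugacy class has finitely many markings. Moreover $\cX'$ is Zariski closed. Indeed, the post-critical set of $\ell_{\la,\tau}$ is $\{0,1,\infty,\la\}$. So if $\cX'$ is not empty, the post-critical set of every $g$ consists of the four points $z_s$ with $s\in f(S)$. In the coordinate in which these points are $0,1,\infty,\la$ in a fixed order, $\cX'$ is given by the closed condition that $g$ is one of the four maps $\ell_{\la,\tau}$.

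It follows that $(f,S)$ is isolated in $\cX(\Fbar)$, that is, $\dim A/pA=0$. Hence $\dim A=1$, and $A$ has a quotient $A'$ which is a one-dimensional local domain of characteristic $0$. As $\cX$ is of finite type over $\bZ$, the fraction field of $A'$ is a number field. The ring $A'$ is dominated by a valuation ring of $\Qbar$. After applying an automorphism of $\Qbar$, we may suppose that this ring is $\cO_p$, and that the resulting point of $\cX(\cO_p)$ reduces to $(f,S)$. This point is the required lift.\qed

\subsection{Examples in small characteristic}\label{sec:examples}
Suppose that $0<p\le d$, and set
\[f_t(z)=\frac{t(z-1)^d}{z}\ \text{ if } p\mid d~,\qquad
f_t(z)=\frac{t(z-1)^p}{z^d}\ \text{ if } p\nmid d~.\]
These maps have degree $d$, and $f_t^*(dz/z)=c\,dz/z$ with $c=-1$ and $c=-d$ respectively. Their critical points lie in the forward invariant set $\{1,0,\infty\}$, so they are PCF. The point $1$ is the only wildly ramified point, and $1\mapsto0\mapsto\infty$. Hence the maps $f_t$, $t\in k^*$, are pairwise non-conjugate, and none is a flexible Latt\`es map. When $d\ge3$, the cycle contained in $\{0,\infty\}$ is superattracting, and any other cycle of period $n$ has multiplier $c^n$. So all the $\Lambda_n(f_t)$ are independent of $t$. This proves the optimality claimed in the introduction.

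\smallskip
In contrast with Theorem~\ref{thm:main2}, the condition $p>d$ cannot be replaced by tame ramification in Theorem~\ref{thm:main3} and Corollary~\ref{cor:lift}. In characteristic $3$, the usual normal form of cubic maps with fixed critical points at $0$, $1$ and $\infty$ becomes
\[f_t(z)=\frac{z^2(z+t)}{1-t-tz}~,\qquad
f_t'(z)=\frac{tz(z-1)(z-t+1)}{(1-t-tz)^2}~.\]
For $t\notin\mathbb{F}_3$, the four critical points $0,1,\infty,t-1$ are simple and fixed. We get a non-isotrivial family of tamely ramified PCF maps. In characteristic $0$, the formula $\sum(1-\la_i)^{-1}=1$ on the multipliers of the fixed points prevents a cubic map from having four fixed critical points. So no member of this family admits a lift as in Corollary~\ref{cor:lift}.

\begin{thebibliography}{BIJL14}

\bibitem[Bak68]{baker} I.~N. Baker. Repulsive fixpoints of entire functions. \emph{Math. Z.} 104 (1968), 252--256.

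\bibitem[BR10]{BR} M.~Baker and R.~Rumely. \emph{Potential theory and dynamics on the Berkovich projective line}. Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

\bibitem[Ben08]{islands} R.~L. Benedetto. An Ahlfors islands theorem for non-Archimedean meromorphic functions. \emph{Trans. Amer. Math. Soc.} 360 (2008), 4099--4124.

\bibitem[Ben19]{benedetto} R.~L. Benedetto. \emph{Dynamics in one non-Archimedean variable}. Grad. Stud. Math. 198, Amer. Math. Soc., 2019.

\bibitem[BIJL14]{BIJL} R.~L. Benedetto, P.~Ingram, R.~Jones and A.~Levy. Attracting cycles in $p$-adic dynamics and height bounds for postcritically finite maps. \emph{Duke Math. J.} 163 (2014), 2325--2356.

\bibitem[Deu41]{deuring} M.~Deuring. Die Typen der Multiplikatorenringe elliptischer Funktionenk\"orper. \emph{Abh. Math. Sem. Univ. Hamburg} 14 (1941), 197--272.

\bibitem[DH93]{DH} A.~Douady and J.~H. Hubbard. A proof of Thurston's topological characterization of rational functions. \emph{Acta Math.} 171 (1993), 263--297.

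\bibitem[Fav25]{favre} C.~Favre. Blow-up of multipliers in meromorphic families of rational maps. arXiv:2504.20284.

\bibitem[FRL10]{FRL10} C.~Favre and J.~Rivera-Letelier. Th\'eorie ergodique des fractions rationnelles sur un corps ultram\'etrique. \emph{Proc. Lond. Math. Soc.} 100 (2010), 116--154.

\bibitem[FRL25]{FRL25} C.~Favre and J.~Rivera-Letelier. Rigidit\'e, expansion et entropie en dynamique non-archim\'edienne. arXiv:2504.20280.

\bibitem[FIP26]{FIP} A.~Ferraguti, P.~Ingram and C.~Pagano. Abelian dynamical Galois groups over global function fields. arXiv:2609.24920.

\bibitem[Gro71]{SGA1} A.~Grothendieck. \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}. Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Ing12]{ingram12} P.~Ingram. A finiteness result for post-critically finite polynomials. \emph{Int. Math. Res. Not.} (2012), 524--543.

\bibitem[Ing26]{ingram26} P.~Ingram. Post-critically finite polynomials in characteristic $p$. arXiv:2610.15648.

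\bibitem[JX23]{JX} Z.~Ji and J.~Xie. Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics. \emph{Forum Math. Pi} 11 (2023), e11.

\bibitem[Lev12]{levy-thurston} A.~Levy. An algebraic proof of Thurston's rigidity for maps with a superattracting cycle. arXiv:1201.1969.

\bibitem[Lev13]{levy-mcmullen} A.~Levy. The McMullen map in positive characteristic. arXiv:1304.2834.

\bibitem[Liv72]{livsic} A.~N. Liv\v{s}ic. Cohomology of dynamical systems. \emph{Math. USSR-Izv.} 6 (1972), 1278--1301.

\bibitem[Luo22]{luo} Y.~Luo. Trees, length spectra for rational maps via barycentric extensions, and Berkovich spaces. \emph{Duke Math. J.} 171 (2022), 2943--3001.

\bibitem[McM87]{mcmullen} C.~McMullen. Families of rational maps and iterative root-finding algorithms. \emph{Ann. of Math.} 125 (1987), 467--493.

\bibitem[Mil06]{milnor} J.~Milnor. On Latt\`es maps. In \emph{Dynamics on the Riemann sphere}, Eur. Math. Soc., 2006, 9--43.

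\bibitem[Pin13]{pink} R.~Pink. Finiteness and liftability of postcritically finite quadratic morphisms in arbitrary characteristic. arXiv:1305.2841.

\bibitem[Sil98]{silverman} J.~H. Silverman. The space of rational maps on $\bP^1$. \emph{Duke Math. J.} 94 (1998), 41--77.

\bibitem[Zdu90]{zdunik} A.~Zdunik. Parabolic orbifolds and the dimension of the maximal measure for rational maps. \emph{Invent. Math.} 99 (1990), 627--649.

\bibitem[Zha26]{zhang} G.-R. Zhang. Generic reconstruction of rational maps from multipliers of periods one and two. arXiv:2609.07383.

\end{thebibliography}

\end{document}
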